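\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{xpl}{Example}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\R}{\mathbb{R}}
\begin{document}

\title{Yamabe Invariants and Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Harmonic spinors on the universal cover are used to compute the Yamabe
invariants of positive-scalar-curvature 4-manifolds with many different
fundamental groups, including every group with a finite 2-dimensional
classifying space. The matching lower bound comes from a surgery inequality
whose threshold exceeds the Yamabe invariant of the complex projective plane.
\end{abstract}

\bigskip

The {\em Yamabe constant} of a Riemannian 4-manifold $(M,g)$ with scalar
curvature $s$ is the conformal invariant
$$Y(M,[g])=\inf_u \frac{\int_M (6|du|^2+su^2)\,d\mu}{\|u\|_{4}^2},$$
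where $u\not\equiv 0$ runs over compactly supported Lipschitz functions.
For closed $M$, its supremum over all conformal classes is the {\em Yamabe
invariant} $Y(M)$ \cite{kob,sch}. This is at most $Y(S^4)=8\sqrt6\,\pi$, and is
positive exactly when $M$ carries a metric with $s>0$. Few positive values are
known, and one would like to understand how they depend on the fundamental
group. In dimension 3 the dependence is strong: a manifold whose invariant
exceeds that of $\R\mathbb{P}^3$ has free fundamental group \cite{bn,an}.
In dimension 4, the basic computation below the value of the sphere also
concerns free groups \cite{leb,gl}:

\begin{thm}[LeBrun, Gursky--LeBrun]\label{old}
For every $m\geq 0$,
$$Y\big(\CP\,\#\,m(S^1\times S^3)\big)=12\sqrt2\,\pi .$$
\end{thm}

Our purpose is to allow relations. Given a presentation of a group $G$ with $m$
generators and $r$ relators, attach $m$ 1-handles and $r$ 2-handles to the
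5-ball accordingly, with any framings, so as to get an oriented 5-manifold $W$.
We call $N=\partial W$ a {\em 4-manifold of the presentation}. It has
$\pi_1(N)=G$, and is obtained from $\#m(S^1\times S^3)$ by surgery on $r$
circles. The real Betti numbers of $G$ always satisfy
$m-r\leq b_1(G)-b_2(G)$, and we call the presentation {\em rationally
efficient} if equality holds. Aspherical presentations have this property.
So do one-relator presentations, balanced presentations of finite groups, and
the standard presentations of $\mathbb{Z}^n$ and of the other right-angled
Artin groups.

\begin{thm}\label{main}
Let $N$ be a 4-manifold of any finite presentation of a group $G$.
Then $Y(N)>Y(\CP)$. If the presentation is rationally efficient, then
$$Y(\CP\,\#\,N)=12\sqrt2\,\pi ,$$
and, unless $G$ is trivial, no conformal class attains this value.
\end{thm}

Neither half of the proof of Theorem \ref{old} applies as it stands. Its upper
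bound uses the vanishing of $b_-$, while here $b_-=b_2(G)$ may be arbitrarily
large. Its lower bound uses only connected sums, and the estimate of Ammann,
Dahl and Humbert for surgery on circles \cite{adh3} gives $38.9$, well short of
$12\sqrt2\,\pi\approx 53.3$. We treat these two points in turn.

\section{Twisted Harmonic Spinors}

The estimate in this section is modeled on that of Gursky and LeBrun
\cite{gl}. The device of twisting by a real cohomology class on the universal
cover is due to Gromov \cite{gro}, and was applied to positive scalar curvature
by Mathai \cite{mat}. We use it to remove the anti-self-dual part of the
curvature.

Let $(M,g)$ be a closed, connected, oriented Riemannian 4-manifold with
signature $\tau$ and universal cover $p:\tilde M\to M$. A class
$x\in H^2(M,\R)$ is {\em aspherical} if $p^*x=0$. Fix a spin$^c$ structure with
determinant line bundle $L$, and put $c=c_1(L)\in H^2(M,\R)$. Let $x$ be
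aspherical, and let $\alpha$ be a closed 2-form representing $c+x$. If $A_0$ is
a unitary connection on $L$ with curvature $-2\pi i\gamma$, then
$p^*(\alpha-\gamma)=d\theta$ for a real 1-form $\theta$, and
$A=p^*A_0-2\pi i\theta$ is a unitary connection on $p^*L$ with
$$F_A=-2\pi i\,p^*\alpha .$$
The corresponding Dirac operator $D_A$ on $\tilde M$, from positive to negative
spinors, commutes with a projective action of $\pi_1(M)$. The twisted form
\cite[\S2.3]{gro}, \cite{mat} of Atiyah's $L^2$ index theorem states that the
von Neumann dimensions of its $L^2$ kernel and cokernel satisfy
\begin{equation}\label{ind}
\dim_{\pi_1}\ker D_A-\dim_{\pi_1}\ker D_A^*=\frac{(c+x)^2-\tau}{8}.
\end{equation}
In particular, if $(c+x)^2>\tau$ there is a non-zero positive spinor
$\Phi\in L^2$ with $D_A\Phi=0$.

We will say that $({\cal A},c)$ is an {\em admissible pair} if
${\cal A}\subset H^2(M,\R)$ is a space of aspherical classes of dimension
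$b_-(M)$, if $c$ is the first Chern class of a spin$^c$ structure, and if
$${\cal A}\cdot{\cal A}=0,\qquad c\cdot{\cal A}=0,\qquad c^2>\tau .$$

\begin{xpl}
Let $N=\partial W$ be a 4-manifold of a rationally efficient presentation of
$G$. Since $W$ is homotopy equivalent to the presentation 2-complex,
$$b_2(W)=b_1(G)-m+r=b_2(G).$$
The injection $H^2(G,\R)\to H^2(W,\R)$ is therefore onto. The restriction map
$H^2(W,\R)\to H^2(N,\R)$ is injective because $H^2(W,N)\cong H_3(W)=0$. Its
image ${\cal A}$ thus has dimension $b_2(W)$ and consists of classes pulled back
from $BG$, and ${\cal A}\cdot{\cal A}=0$ by Stokes' theorem. From $\tau(N)=0$,
$\chi(N)=2\chi(W)$ and $b_1(N)=b_1(W)$ we get $b_-(N)=b_2(W)$. Finally, $W$ has a
spin$^c$ structure because $H^3(W,\mathbb{Z})=0$, and the restriction of this
structure to $N$ has first Chern class $c_N\in{\cal A}$.

On $M=\CP\,\#\,N$, set $c=3H+c_N$, where $H$ is the hyperplane class. The classes
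in ${\cal A}$ are still pulled back from $BG$, and $b_-(M)=b_-(N)$. Hence
$({\cal A},c)$ is an admissible pair, with $c^2=9$ and $\tau=1$. \hfill$\Box$
\end{xpl}

\begin{thm}\label{upper}
If $M$ has an admissible pair $({\cal A},c)$, then every metric $g$ on $M$
satisfies
$$Y(M,[g])\leq 4\pi\sqrt{2c^2}.$$
If equality holds and $\tau>0$, then $M$ is simply connected.
\end{thm}

\begin{proof}
Write $H^2(M,\R)={\cal H}^+\oplus{\cal H}^-$ for the splitting into self-dual and
anti-self-dual $g$-harmonic forms. The intersection form is positive definite on
${\cal H}^+$ and vanishes on ${\cal A}$, so the projection
${\cal A}\to{\cal H}^-$ is injective. By dimension count it is onto. We may
therefore choose $x\in{\cal A}$ so that the harmonic representative $\alpha$ of
$c+x$ is self-dual. Then $\|\alpha\|_2^2=(c+x)^2=c^2$, and the function
$V=4\sqrt2\,\pi|\alpha|$ has
$$\|V\|_2=4\pi\sqrt{2c^2}.$$
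By (\ref{ind}), there is a non-zero positive $L^2$ spinor $\Phi$ on $\tilde M$
with $D_A\Phi=0$.

Define functions on $M$ by summing over the fibers of $p$:
$$\rho(z)=\sum_{p(\tilde z)=z}|\Phi|^2(\tilde z),\qquad
e(z)=\sum_{p(\tilde z)=z}|\nabla_A\Phi|^2(\tilde z).$$
The restrictions of $A$ to the various lifts of a small ball in $M$ have the same
curvature, and so are gauge equivalent. Interior elliptic estimates thus hold on
these lifts with uniform constants. Since $\Phi\in L^2$, both sums converge with
all derivatives.

Clifford multiplication by $F_A^+$ has operator norm $\sqrt2\,|F_A^+|$. With
$\Delta=d^*d$, the Lichnerowicz formula
$D_A^*D_A=\nabla_A^*\nabla_A+\frac s4+\frac12F_A^+$ therefore gives
\begin{equation}\label{lich}
-2\Delta\rho\geq 4e+(s-V)\rho .
\end{equation}
In any orthonormal frame, the Dirac equation gives
$|\nabla_1\Phi|^2\leq3\sum_{j>1}|\nabla_j\Phi|^2$, and hence the refined Kato
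inequality $\big|d|\Phi|^2\big|\leq\sqrt3\,|\Phi|\,|\nabla_A\Phi|$. Summing, and
using Cauchy--Schwarz, we obtain $|d\rho|^2\leq3\rho e$. For $\delta>0$, the
smooth function $u_\delta=(\rho+\delta)^{1/3}$ consequently satisfies
$$-6\Delta u_\delta
=(\rho+\delta)^{-2/3}\left(-2\Delta\rho-\frac43\,\frac{|d\rho|^2}{\rho+\delta}\right)
\geq (s-V)\,\rho\,(\rho+\delta)^{-2/3}.$$
Multiplying by $u_\delta$ and integrating, we find that
\begin{align*}
\int_M(6|du_\delta|^2+su_\delta^2)\,d\mu
&\leq\int_M(V\rho+s\delta)(\rho+\delta)^{-1/3}d\mu\\
&\leq\|V\|_2\,\|u_\delta\|_4^2+\delta^{2/3}\int_M|s|\,d\mu .
\end{align*}
As $\delta\to0$, $u_\delta$ converges uniformly to $u=\rho^{1/3}\not\equiv0$.
Thus $Y(M,[g])\leq\|V\|_2$.

Suppose that equality holds. The $u_\delta$ are bounded in $W^{1,2}$, and by
lower semicontinuity $u$ minimizes the Yamabe quotient. It is therefore smooth
and positive. Replace $g$ by $u^2g$ and $\Phi$ by $u^{-3/2}\Phi$. The new spinor
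is again harmonic, $\|V\|_2$ is unchanged, and now $\rho\equiv1$. So
(\ref{lich}) says that $4e\leq V-s$, whereas
$$\int_M s\,d\mu=\|V\|_2\,\mathrm{Vol}(M)^{1/2}\geq\int_M V\,d\mu .$$
Hence $\Phi$ is parallel. As it lies in $L^2$, the cover $\tilde M$ is compact.
A parallel positive spinor makes $\tilde M$ a K\"ahler surface with the given
orientation, and its scalar curvature is a positive constant. It therefore has no
non-zero holomorphic 2-forms, and $b_+(\tilde M)=1$. Thus
$|\pi_1(M)|\,\tau=\tau(\tilde M)\leq1$, and $\pi_1(M)$ is trivial.
\end{proof}

\section{The Surgery Inequality}

For $0\leq\kappa\leq1$, let $H^2_\kappa$ be the simply connected complete surface
of curvature $-\kappa^2$, and let $Y_\kappa$ be the Yamabe constant of its product
with the unit 2-sphere. The surgery theorem of Ammann, Dahl and Humbert
\cite{adh1}, in the form given in \cite{adh2,adh3}, says that if $M'$ is obtained
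from a closed 4-manifold $M$ by surgery on a circle, then
\begin{equation}\label{adh}
Y(M')\geq\min\Big\{Y(M),\ \inf_{0\leq\kappa\leq1}Y_\kappa\Big\}.
\end{equation}
Since $H^2_1\times S^2$ is conformal to the complement of a circle in $S^4$, we
have $Y_1=Y(S^4)$. At the other end, Petean and Ruiz \cite{pr} showed that
$Y_0\geq0.68\,Y(S^4)$. We need to exceed $Y(\CP)=\frac{\sqrt3}{2}Y(S^4)$, where
$\frac{\sqrt3}{2}<0.867$.

\begin{thm}\label{flat}
The Yamabe constant of $\R^2\times S^2$ satisfies $Y_0\geq0.88\,Y(S^4)$.
\end{thm}

\begin{proof}
We regard $\R^2\times S^2$ as the product of the cylinder $Z=\R\times S^2$ with a
line, and combine sharp inequalities on these two factors. On $\R^3$, Lieb's
inequality \cite{lieb} states that
$$\langle U,\Delta^{3/4}U\rangle\geq S\,\|U\|_4^2,\qquad
S=\sqrt2\,\pi\,\frac{\Gamma(9/4)}{\Gamma(3/4)} .$$
Apply this to $U(x)=|x|^{-3/4}v(\log|x|,x/|x|)$, where $v\in C_c^\infty(Z)$, so
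that $\|U\|_4=\|v\|_4$. Let $\hat v_{\ell j}(\xi)$ denote the coefficients of $v$
under the unitary Fourier transform on $\R$ and the expansion in orthonormal
spherical harmonics of degree $\ell$. The Mellin transform diagonalizes the
left-hand side (see \cite{yaf}), and the inequality becomes
\begin{equation}\label{cyl}
\sum_{\ell,j}\int_\R P_\ell(\xi)\,|\hat v_{\ell j}(\xi)|^2\,d\xi\geq S\,\|v\|_4^2,
\end{equation}
where
$$P_\ell(\xi)=2^{3/2}R(w),\qquad
R(w)=\left|\frac{\Gamma(w+\frac78)}{\Gamma(w+\frac18)}\right|^2,\qquad
w=\frac{\ell+\frac12+i\xi}{2}.$$
Define $k>0$ by $k^2=\xi^2+\ell(\ell+1)+\frac13=4(|w|^2+\frac1{48})$. We claim that
\begin{equation}\label{symb}
P_\ell(\xi)\leq1.05\,k^{3/2},
\end{equation}
or equivalently that $R(w)\leq1.05\,(|w|^2+\frac1{48})^{3/4}$.

For $\Re w>0$, Malmst\'en's integral for $\log\Gamma$ gives
$$\log\frac{\Gamma(w+\frac78)}{\Gamma(w+\frac18)}=\frac34\log w+
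\int_0^\infty e^{-wt}\left[\frac34-\frac{\sinh(3t/8)}{\sinh(t/2)}\right]\frac{dt}{t}.$$
By the product formula for $\sinh$, the expression in brackets lies between $0$
and $\frac34(\frac14-\frac9{64})\frac{t^2}{6}=\frac{7t^2}{512}$. Hence
\begin{equation}\label{gam}
R(w)\leq|w|^{3/2}\exp\frac{7}{256(\Re w)^2}.
\end{equation}
If $\ell\geq1$, then $\Re w\geq\frac34$, and (\ref{symb}) follows because
$e^{7/144}<1.05$. If $\ell=0$, put $q=\xi^2/4$. The functional equation for
$\Gamma$, together with (\ref{gam}) at $w+1$, yields
$$R(w)\leq e^{7/400}\,\big(q+\tfrac{25}{16}\big)^{3/4}\,
\frac{q+\frac9{64}}{q+\frac{81}{64}}.$$
Since $(9/64)^4<0.68/12^3$, H\"older's inequality gives
$$q+\tfrac9{64}\leq\big(q+\tfrac1{12}\big)^{3/4}(q+0.68)^{1/4},$$
and comparison of coefficients shows that
$$\big(q+\tfrac{25}{16}\big)^3(q+0.68)
\leq q^4+5.4q^3+10.55q^2+8.8q+2.6
\leq1.1\,\big(q+\tfrac{81}{64}\big)^4 .$$
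Thus $R(w)\leq e^{7/400}(1.1)^{1/4}(q+\frac1{12})^{3/4}$. Here
$q+\frac1{12}=|w|^2+\frac1{48}$, and the constant is less than $1.05$. This
proves (\ref{symb}).

On the line we use Nagy's inequality \cite{nagy}
$$\int_\R(|f'|^2+k^2|f|^2)\,dy\geq\frac{4}{\sqrt3}\,k^{3/2}\,\|f\|_4^2,$$
for which $\mathrm{sech}\,ky$ is extremal. Let $u\in C_c^\infty(Z\times\R)$, and
transform it in the $Z$ variables only. Applying Nagy's inequality, (\ref{symb}),
Minkowski's inequality and (\ref{cyl}), in this order, we get
\begin{align*}
\int(6|du|^2+2u^2)\,d\mu
&=6\sum_{\ell,j}\iint\big(|\partial_y\hat u_{\ell j}|^2
   +k^2|\hat u_{\ell j}|^2\big)\,dy\,d\xi\\
&\geq\frac{8\sqrt3}{1.05}\sum_{\ell,j}\int P_\ell(\xi)\,
   \big\|\,|\hat u_{\ell j}(\xi,\cdot)|^2\big\|_{L^2(dy)}\,d\xi\\
&\geq\frac{8\sqrt3}{1.05}\,\Big\|\sum_{\ell,j}\int P_\ell(\xi)\,
   |\hat u_{\ell j}(\xi,\cdot)|^2\,d\xi\Big\|_{L^2(dy)}\\
&\geq\frac{8\sqrt3\,S}{1.05}\,\|u\|_4^2 .
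\end{align*}
Since $\Gamma(9/4)/\Gamma(3/4)=0.9245\ldots>1.05\times0.88$, the last constant
exceeds $0.88\times8\sqrt6\,\pi$.
\end{proof}

It remains to deal with $0<\kappa<1$. Interpolation between the two ends was
already used in \cite{adh3}, and symmetrization in \cite{pr}. The point here is
that after symmetrization the interpolation loses nothing.

Let $E_\kappa$ denote the numerator of the Yamabe quotient of
$H^2_\kappa\times S^2$, whose scalar curvature is $2(1-\kappa^2)$. Given a
compactly supported Lipschitz function $u$, replace each $|u(\cdot,z)|$,
$z\in S^2$, by its symmetric decreasing rearrangement about a fixed point of
$H^2_\kappa$. The result $u^*$ is Lipschitz and compactly supported, and has the
same $L^2$ and $L^4$ norms as $u$. The Dirichlet energy in the $H^2_\kappa$
directions does not increase, by the P\'olya--Szeg\H{o} inequality. Nor does the
energy in the $S^2$ directions, because rearrangement is a contraction of
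$L^2(H^2_\kappa)$; see \cite{bae} for these facts. Thus
$E_\kappa(u)\geq E_\kappa(u^*)$.

Now write $u^*=U(a,z)$, where $a$ is the area of the geodesic disk about the
center whose boundary passes through the given point. This boundary has squared
length $4\pi a+\kappa^2a^2$, so that
\begin{align*}
E_\kappa(u^*)&=\int_{S^2}\!\int_0^\infty
\Big[6(4\pi a+\kappa^2a^2)\,U_a^2+6|d_zU|^2+2(1-\kappa^2)U^2\Big]\,da\,dz,\\
\|u^*\|_4^4&=\int_{S^2}\!\int_0^\infty U^4\,da\,dz .
\end{align*}
The first expression is affine in $\kappa^2$, and the second does not involve
$\kappa$. The same $U$ defines compactly supported Lipschitz functions $u_0$ on
$\R^2\times S^2$ and $u_1$ on $H^2_1\times S^2$, and therefore
$$E_\kappa(u)\geq(1-\kappa^2)E_0(u_0)+\kappa^2E_1(u_1)
\geq\big[(1-\kappa^2)Y_0+\kappa^2Y_1\big]\,\|u\|_4^2 .$$
Since $Y_1=Y(S^4)\geq Y_0$, the infimum in (\ref{adh}) is $Y_0$. Together with
Theorem \ref{flat}, this establishes the surgery inequality we need:

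\begin{thm}\label{surg}
If $M'$ is obtained from a closed 4-manifold $M$ by surgery on a circle, then
$$Y(M')\geq\min\{Y(M),Y_0\},$$
where $Y_0$ is the Yamabe constant of the product $\R^2\times S^2$. Moreover,
$$Y_0\geq0.88\,Y(S^4)>Y(\CP).$$
\end{thm}

Now $\#m(S^1\times S^3)$ has the same Yamabe invariant as $S^4$ \cite{kob,sch}.
Applying Theorem \ref{surg} once for each relator, we see that
$Y(N)\geq Y_0>Y(\CP)$ for a 4-manifold $N$ of any finite presentation. By
Kobayashi's inequality \cite{kob}, the invariant of a connected sum of two
manifolds with positive invariants is at least the smaller of the two. Hence
$$Y(\CP\,\#\,N)\geq12\sqrt2\,\pi .$$
If the presentation is rationally efficient, Theorem \ref{upper} and the Example
show that every conformal class on $\CP\,\#\,N$ has Yamabe constant at most
$4\pi\sqrt{18}=12\sqrt2\,\pi$, with strict inequality when $G$ is non-trivial.
Theorem \ref{main} follows.

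Rational efficiency was used only for the upper bound. The argument does not
decide whether that hypothesis can be dropped.

\end{document}
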